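\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.6cm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{problem*}{Problem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CM}{\mathcal M}
\newcommand{\CE}{\mathcal E}
\newcommand{\CK}{\mathcal K}
\newcommand{\CV}{\mathcal V}
\newcommand{\q}{\mathfrak q}
\newcommand{\cc}{\mathfrak c}
\newcommand{\g}{\mathsf g}
\newcommand{\M}{\mathsf M}
\newcommand{\ve}{\varepsilon}
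\newcommand{\e}{\mathrm e}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Pointwise multiple ergodic theorems with multiplicative weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the double ergodic averages of two commuting transformations, weighted by a multiplicative function of modulus at most $1$, converge almost everywhere whenever the weight has a mean value on every arithmetic progression. The limit is zero for aperiodic weights. This solves a problem of Frantzikinakis and Host, who posed it for the pair $T,T^2$. For any number of commuting transformations and arbitrary polynomial iterates, we prove almost everywhere convergence to zero if the weight is non-pretentious on the large primes.
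\end{abstract}

\maketitle

\section{Introduction and main results}
\subsection{Introduction}
Let $f$ be a multiplicative function of modulus at most $1$ that has a mean value on every arithmetic progression. N.~Frantzikinakis and B.~Host \cite[Theorem~1.1]{FH} proved that polynomial multiple ergodic averages of commuting transformations, weighted by $f$, converge in the mean. The limit vanishes if $f$ is aperiodic, that is, if all these mean values are zero. They asked whether both conclusions hold almost everywhere for the averages
$$
\frac1N\sum_{n=1}^N f(n)\, F(T^nx)\, G(T^{2n}x)
$$
(see also \cite[Problem~12]{F}). We show that they do, and that the second transformation need not be a power of the first.

\begin{theoremA}
Let $f$ be as above and let $T,S$ be commuting measure preserving transformations of a probability space $(X,\mu)$. Then for all $F,G\in L^\infty(\mu)$ the averages
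\begin{equation}\label{E:double}
\frac1N\sum_{n=1}^N f(n)\, F(T^nx)\, G(S^nx)
\end{equation}
converge almost everywhere. If $f$ is aperiodic, the limit is $0$.
\end{theoremA}

For the arithmetic sets studied in \cite{FH} we can handle any number of transformations. Write $\omega(n)$ and $\Omega(n)$ for the number of prime factors of $n$, counted without and with multiplicity.

\begin{theoremB}
Let $T_1,\dots,T_\ell$ be commuting measure preserving transformations of $(X,\mu)$, let $F_1,\dots,F_\ell\in L^\infty(\mu)$, and let $a,b\in\N$. Then, almost everywhere,
$$
\frac1N\sum_{\substack{n\le N\\ \omega(n)\equiv a\bmod b}}T_1^nF_1\cdots T_\ell^nF_\ell-\frac1{bN}\sum_{n\le N}T_1^nF_1\cdots T_\ell^nF_\ell\longrightarrow0 .
$$
\end{theoremB}

The Gowers uniformity established in \cite{FH} is not enough for such statements: there are Gowers uniform sets along which even Birkhoff's theorem fails \cite{BK}. Our proof has two parts. The first is a decomposition of an arbitrary multiplicative function whose uniform component saves any power of $\log N$ (Section~\ref{S:structure}). This suffices for Theorem~B. In general, however, the contribution of the structured component may decay arbitrarily slowly, and the scales cannot be treated one at a time. The second part consists of maximal inequalities that gain a power of the $U^3$-norm of the weight (Section~\ref{S:maximal}). The gain arises because, at each scale, the set where the average is large is sparse along both the $T$-orbits and the $S$-orbits.

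\subsection{Convergence results}
We first fix some terminology.

\begin{definition}
Let $\CM$ be the set of multiplicative $f\colon\N\to\C$ with $|f|\le1$, and let $\CM_{conv}$ consist of those with a mean value on every infinite arithmetic progression. A \emph{twisted character} is a function $\psi(n)=\chi(n)n^{it}$, where $t\in\R$ and $\chi$ is a primitive Dirichlet character of modulus $r\ge1$. We put $\q(\psi):=r(2+|t|)$ and
$$
\D(f,g;a,b)^2:=\sum_{a<p\le b}\frac{1-\Re f(p)\overline{g(p)}}p,\qquad y_N:=\exp\big((\log N)^{1/3}\big).
$$
We say that $f\in\CM$ is \emph{non-pretentious on the large primes} if for every $A>0$
$$
\lim_{N\to\infty}\ \inf_{\q(\psi)\le(\log N)^A}\D(f,\psi;y_N,N)=\infty .
$$
\end{definition}

Theorem~A is part of a statement that covers all of $\CM$.

\begin{theorem}\label{T:1}
For every $f\in\CM$ there are complex numbers $u_N$ of modulus $1$, depending only on $f$, with the following property. For all commuting measure preserving $T,S$ and all $F,G\in L^2(\mu)$, the averages \eqref{E:double} multiplied by $u_N$ converge almost everywhere. If $f\in\CM_{conv}$ one can take $u_N=1$, and if $f$ is aperiodic the limit is $0$.
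\end{theorem}

Finite rotations show that the conditions in the last sentence are also necessary. Next, let $T_1,\dots,T_\ell$ be invertible commuting measure preserving transformations, $F_1,\dots,F_m\in L^\infty(\mu)$, and $p_{i,j}\colon\Z\to\Z$ polynomials. We put
\begin{equation}\label{E:V}
V_n:=\prod_{j=1}^m T_1^{p_{1,j}(n)}\cdots T_\ell^{p_{\ell,j}(n)}F_j .
\end{equation}

\begin{theorem}\label{T:2}
If $f\in\CM$ is non-pretentious on the large primes, then $\frac1N\sum_{n\le N}f(n)V_n\to0$ almost everywhere for every sequence \eqref{E:V}. The hypothesis holds in each of the following cases:
\begin{enumerate}[(i)]
\item $f(p)=\e(\alpha)$ for all primes $p$, where $\alpha\in\R\setminus\Z$;
\item $f$ has the Siegel--Walfisz property: for every $B>0$, its sum over any residue class in $[1,x]$ of modulus at most $(\log x)^B$ is $O_B(x(\log x)^{-B})$.
\end{enumerate}
\end{theorem}

The following consequence contains Theorem~B.

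\begin{corollary}\label{C:sets}
Let $E=\{n\colon\omega(n)\alpha\in I\}$ or $E=\{n\colon\Omega(n)\alpha\in I\}$, where $\alpha\in\R/\Z$ and $I\subset\R/\Z$ is Riemann-measurable. Then $E$ has a density $d(E)$, and for every sequence \eqref{E:V}
$$
\frac1N\sum_{n\le N}\big(\one_E(n)-d(E)\big)V_n\to0\quad\text{almost everywhere.}
$$
\end{corollary}

So the averages along $E$ converge pointwise whenever the unweighted ones do, for instance for $T_1^{p_1(n)}F_1\cdots T_\ell^{p_\ell(n)}F_\ell$ with $p_i\in\Z[n]$ of distinct degrees \cite{KMPWW}.

\subsection{Earlier work and an open problem}
For $f=1$ and powers of one transformation, Theorem~A is the double recurrence theorem of J.~Bourgain \cite{B90}. J.~Ter\"av\"ainen \cite{Te} treated the M\"obius and Liouville weights, for polynomial iterates of one transformation and for linear iterates of commuting ones. He also treated Siegel--Walfisz weights, possibly unbounded, for one transformation and polynomials of distinct degrees. Theorem~\ref{T:2} removes these two restrictions for weights in $\CM$. J.~Fornal and B.~Krause \cite{FK} proved double recurrence, for powers of one transformation, with weights that are well approximated by the partial sums of a fixed rational Fourier series. A preprint of E.~H.~el Abdalaoui \cite{Ab} announces the aperiodic case of Theorem~A for powers of one transformation; the later article \cite{Te} treats the problem as open, and we do not use \cite{Ab}.

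We rely on a method from the recent work of OpenAI on the triangular Hilbert transform \cite{O1,O2}. The matrix energy of Section~\ref{SS:energy}, its behavior under the heat flow, the trace inequality, and the idea of paying for each change of the test function come from there. We give full proofs, because we need kernels that are not odd, periodic weights, and a bound that detects sparse test functions. The case $f=1$ of Theorem~A (Corollary~\ref{C:unweighted}) should be regarded as a consequence of their method. Other borrowed ideas are credited where they are used.

Pointwise convergence for all sequences \eqref{E:V} and all $f\in\CM_{conv}$ would include the commutative case of the Furstenberg--Bergelson--Leibman conjecture. We do not prove this, and we also leave the following question open.

\begin{problem*}
Does the conclusion of Theorem~\ref{T:2} hold for every aperiodic $f\in\CM$?
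\end{problem*}

The only missing ingredient is a version of Proposition~\ref{P:block} for general iterates.

\subsection{Notation and conventions}
We write $[N]:=\N\cap[1,N]$, $\e(t):=e^{2\pi it}$ and $\Delta_hw(n):=w(n)\overline{w(n+h)}$. The symbol $\E$ denotes an average over a finite set or over a period, and $*$ between arithmetic functions is Dirichlet convolution. The positive constants $c,C$ may change from line to line. For $W\colon\R\to\C$ we let $W_{(N)}(v):=N^{-1}W(v/N)$, and we put $\varpi(v):=(1+|v|)^{-2}$. Passing to natural extensions, we assume that all transformations are invertible. Unless stated otherwise, $F,G,F_j$ are bounded by $1$.

We denote by $\tau(n)$ the number of divisors of $n$ and by $\tau_Q(n)$ the number of those in $[Q]$. Expanding the power gives, for fixed $k$ and $Q\ge2$,
\begin{equation}\label{E:moments}
\E_n\tau_Q(n)^k+\sum_{n\in\Z}\varpi_{(N)}(n)\tau_Q(n)^k\ll(\log Q)^{2^k}\qquad(N\ge Q^k).
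\end{equation}
The Ramanujan sums are $\cc_q(n):=\sum_{a\in[q],\,(a,q)=1}\e(an/q)=\sum_{d\mid(q,n)}d\boldsymbol\mu(q/d)$, where $\boldsymbol\mu$ is the M\"obius function. Note that $\sum_{n\le x}|\cc_q(n)|\le\tau(q)x$.

\section{Main ingredients}
\subsection{Gowers norms and estimates}
We let
$$
\norm w_{U^s[N]}^{2^s}:=N^{-s-1}\sum_{n,h_1,\dots,h_s\in\Z}\Delta_{h_1}\cdots\Delta_{h_s}(w\one_{[N]})(n),
$$
and for periodic $w$ we let $\norm w_{U^s}^{2^s}:=\E_{n,h}\Delta_{h_1}\cdots\Delta_{h_s}w(n)$. The next lemma is \cite[Lemma~3.5]{FHK} without an error term.

\begin{lemma}\label{L:PET}
For $V_n$ as in \eqref{E:V} we have $\|\frac1N\sum_{n\le N}w(n)V_n\|_2\ll\norm w_{U^s[N]}$, where $s\ge2$ and the implied constant depend only on $m$ and the maximal degree.
\end{lemma}
\begin{proof}
Regard the exponents as $m$ polynomials $\vec p_j$ with values in $\Z^\ell$. If all are constant, the bound holds with $U^1[N]$. Otherwise discard the constant ones and let $\vec p$ be one of least degree among the rest. By invariance of $\mu$, the square of the left side is at most
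$$
\frac1N\sum_{|h|<N}\Big\|\frac1N\sum_n\Delta_h(w\one_{[N]})(n)V_n^h\Big\|_2,
$$
where $V_n^h$ has the exponents $\vec p_j(n)-\vec p(n)$ and $\vec p_j(n+h)-\vec p(n)$. For every $h$, the number of distinct leading coefficients drops in degree $\deg\vec p$ and is unchanged in higher degrees, while $m$ at most doubles. So the process ends in boundedly many steps. We conclude using $N^{-1}\sum_h\|\Delta_h(w\one_{[N]})\|_{U^s[N]}\ll\norm w_{U^{s+1}[N]}^2$ and $\norm w_{U^s[N]}\ll\norm w_{U^{s+1}[N]}$.
\end{proof}

An estimate like part (ii) of the next lemma is also used in \cite{FK}.

\begin{lemma}\label{L:norms}
\begin{enumerate}[(i)]
\item For $s\ge2$ there is $c>0$ such that every twisted character satisfies $\norm\chi_{U^s}\ll r^{-c}$, and $\norm\psi_{U^s[N]}\ll\q(\psi)^{-c}$ for $N\ge\q(\psi)^3$.
\item If $|\gamma_q|\le1/q$, then $\|\sum_{Q/2<q\le Q}\gamma_q\cc_q\|_{U^3}\ll Q^{-1/5}$.
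\end{enumerate}
\end{lemma}
\begin{proof}
(i) Write $\sum_{\iota\in\{0,1\}^s}(-1)^{|\iota|}(v+\iota\cdot h)^{-1}=P(v,h)/\prod_\iota(v+\iota\cdot h)$, where $P$ is a nonzero integer polynomial. We use two standard sublevel bounds: $P$ vanishes modulo $p^j$ on a proportion $O(p^{-cj})$ of the residues, uniformly in $p$, and $|P|\le\ve$ on a subset of measure $O(\ve^c)$ of a fixed bounded set.

If $r=p$, Weil's bound gives $\norm\chi_{U^s}^{2^s}\ll p^{-1/2}$. If $r=p^k$ with $k\ge2$, let $j=\lfloor k/2\rfloor$. Then $\chi(1+p^{k-j}v)=\e(bv/p^j)$ with $p\nmid b$. Averaging over the shifts $n\mapsto n+p^{k-j}v$ removes all terms with $p^j\nmid P(n,h)$, so $\norm\chi_{U^s}^{2^s}\ll p^{-ck}$. The Chinese remainder theorem and $C^{\omega(r)}\ll_\ve r^\ve$ give the first bound.

Splitting the range of $(n,h)$ into cubes of side $r$ gives $\norm\psi_{U^s[N]}^{2^s}=\norm\chi_{U^s}^{2^s}I(t)+O(1/\q(\psi))$, where $I(t)$ is the integral of $\exp(it\sum_\iota(-1)^{|\iota|}\log(v+\iota\cdot h))$ over the region where all $v+\iota\cdot h$ lie in $(0,1]$. Where $|P|>|t|^{-1/2}$, the $v$-derivative of the phase has size at least $|t|^{1/2}$, and for each $h$ this set consists of $O(1)$ intervals on which the derivative is monotone. Hence $I(t)\ll(2+|t|)^{-c}$.

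(ii) The eighth power of the norm is at most $(2/Q)^8$ times the number of tuples $(\theta_\iota)_{\iota\in\{0,1\}^3}$ of fractions modulo $1$, with denominators at most $Q$, whose alternating sum on each face of the cube is $0$. Such a tuple is determined by one face and one more vertex. There are at most $Q^2$ choices for the vertex, and $\E_n|\sum_{q\le Q}\cc_q(n)|^4\le Q^4\E_n\tau_Q(n)^4$ choices for the face. Now use \eqref{E:moments}.
\end{proof}

\subsection{Nilsequences}\label{SS:nil}
We use the terminology of \cite{Le}. Fix $s$ and let $N$ be large. Here and in Lemma~\ref{L:typeII}, $K$ denotes a quantity of size $\exp((\log\log N)^{O(1)})$ that may increase from line to line. A nilsequence $\Phi(g(n)\Gamma)$ on $G/\Gamma$ is \emph{tame} if the degree is at most $s$, the dimension is $(\log\log N)^{O(1)}$, and the complexity and the Lipschitz norm are at most $K$. We write $G_{(j)}$ for the lower central series. In this range of parameters the results that we need read as follows.

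\begin{theorem}[Leng, Sah, Sawhney {\cite[Theorem~1.2]{LSS}}]\label{T:LSS}
If $|w|\le1$ and $\norm w_{U^s[N]}\ge(\log N)^{-O(1)}$, then $|\sum_{n\le N}w(n)\Phi(g(n)\Gamma)|\ge N/K$ for some tame nilsequence.
\end{theorem}

\begin{theorem}[Leng {\cite[Section~1.2]{Le}}]\label{T:Leng}
Let $\Phi(g(n)\Gamma)$ be tame, with $G$ of step $j$, and let $\Phi$ have a nonzero $G_{(j)}$-frequency $\xi$ of size at most $K$. Suppose that $|\sum_{n\le M}\Phi(g(n)\Gamma)|\ge M/K$ for some $M\ge N^{1/2}$. Then there are at most $\dim G$ horizontal characters $\eta_i\colon G\to\R$, of size at most $K$, such that $\norm{\eta_i\circ g}_{C^\infty[M]}\le K$ and $\xi$ vanishes on $G'_{(j)}$, where $G':=\bigcap_i\ker\eta_i$.
\end{theorem}

We also use three auxiliary facts from \cite[Appendices~A and~B]{Le}. First, up to a prescribed error $1/K$, a tame nilsequence is a sum of at most $K$ tame ones that have a $G_{(j)}$-frequency of size at most $K$. Second, suppose that $g(0)=\mathrm{id}$ and that horizontal characters $\eta_i$ of size at most $K$ satisfy $\norm{\eta_i\circ g}_{C^\infty[N]}\le K$. Then $g=\epsilon g'\gamma$, where $\epsilon$ is $(K,N)$-smooth, $g'$ is a polynomial sequence in $\bigcap_i\ker\eta_i$, and $\gamma$ is $K$-rational with $\gamma(n)\Gamma$ of period at most $K$. Third, tameness is preserved by products, by passing to $K$-rational subgroups and quotients, by translations of size $K$, and by normalizing $g(0)=\mathrm{id}$.

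\subsection{Multiplicative functions}
Recall that $\D$ satisfies the triangle inequality. By Hal\'asz's theorem, $f\in\CM$ is aperiodic if and only if $\D(f,\psi;1,\infty)=\infty$ for every twisted character $\psi$ (see \cite[Section~2]{FH2}). Suppose that $\q(\psi),\q(\psi')\le D$, with $D$ large, and that $\chi\ne\chi'$ or $|t-t'|\ge1$. The standard bound $(\log D)^{O(1)}$ for the $L$-function of $\psi\overline{\psi'}$ at $1+1/\log N$ gives
\begin{equation}\label{E:repulsion}
\D(\psi,\psi';D,N)^2\ge\log\log N-O(\log\log D).
\end{equation}
Gallagher's large sieve \cite[Theorem~4]{Ga} states that if $a_n$ is supported on integers with no prime factor up to $Q$, and $Y\ge1$, then
\begin{equation}\label{E:sieve}
\sum_{r\le Q}\log\frac Qr\sum_{\substack{\chi\bmod r\\ \text{primitive}}}\int_{-Y}^Y\Big|\sum_na_n\chi(n)n^{it}\Big|^2dt\ll\sum_n(Q^2Y+n)|a_n|^2 .
\end{equation}
Finally, Rankin's trick with exponent $1/\log y$ gives, for large $y$,
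\begin{equation}\label{E:Rankin}
\sum_{\substack{d>Z\\ d\ y\text{-smooth}}}\frac{\tau(d)^3}d\ll y^{-1/2},\qquad Z:=\exp((\log y)^2).
\end{equation}
We always take $y=y_N$, so that $Z=N^{o(1)}$.

\section{A structure theorem for multiplicative functions}\label{S:structure}
Let $\Psi_N$ be the set of twisted characters with $r\le y$ and $|t|\le y$. For $\psi\in\Psi_N$, let $f_\psi\in\CM$ agree with $f$ on the powers of the primes $p\le y$ and with $\psi$ on the other prime powers.

\begin{theorem}\label{T:structure}
Let $s\ge2$ and $A,\ve>0$, and let $N$ be large in terms of them. Every $f\in\CM$ can be written on $[N]$ as
$$
f=\int_{\Psi_N}f_\psi\,d\sigma_N(\psi)+f_{\rm un}+f_{\rm er},
$$
where $\norm{f_{\rm un}}_{U^s[N]}\le(\log N)^{-A}$, $\E_{n\in[N]}|f_{\rm er}(n)|\le\ve$, and $\sigma_N$ is a complex measure such that $d\sigma_N':=\exp(\D(f,\psi;y,N)^2)\,d|\sigma_N|$ has total mass $O_\ve(1)$.
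\end{theorem}

\subsection{Bilinear sums}
The following argument follows the treatment of type II sums in \cite{GT2,TT,Le}.

\begin{lemma}\label{L:typeII}
Let $h$ be a superposition, of total mass at most $\log N$, of functions $\alpha*\beta$, where $|\alpha|\le1$, $|\beta|\le\log N$ on $[N]$, and $\alpha$ is supported on the primes in $(y,N^{1/4}]$. Suppose that $|\sum_{n\in P}h(n)|\le Ny^{-1/5}$ for every progression $P\subset[N]$. Then $\norm h_{U^s[N]}\le(\log N)^{-A}$, provided that $N$ is large in terms of $s$ and $A$.
\end{lemma}
\begin{proof}
Suppose not. As $h\ll(\log N)^3$, Theorem~\ref{T:LSS} gives
\begin{equation}\label{E:corr}
\Big|\sum_{n\in P}h(n)\Phi(g(n)\Gamma)\Big|\ge N/K
\end{equation}
for a progression $P\subset[N]$ and a tame nilsequence. We show that if $G$ has step $j\ge1$, then \eqref{E:corr} also holds with step at most $j-1$. After at most $s$ repetitions the nilsequence is constant, which contradicts the hypothesis because $K=y^{o(1)}$.

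We may assume that $g(0)=\mathrm{id}$ and that $\Phi$ has a $G_{(j)}$-frequency $\xi$. If $\xi=0$ we pass to $G/G_{(j)}$, so let $\xi\ne0$. The bound \eqref{E:corr} holds for one of the functions $\alpha*\beta$, with $\alpha$ restricted to an interval $(L,2L]$. By the Cauchy--Schwarz inequality, at least $L^2/K$ pairs $p,p'\in(L,2L]$ satisfy
$$
\Big|\sum_{m\colon pm,\,p'm\in P}\Phi(g(pm)\Gamma)\overline{\Phi(g(p'm)\Gamma)}\Big|\ge\frac N{KL}.
$$
Here $m$ runs over a progression in $[N/L]$, whose difference must be at most $K$. We apply Theorem~\ref{T:Leng} along this progression, on $G\times G$ with frequency $(\xi,-\xi)$, and get horizontal characters $(\eta_i,\eta_i')$. Write $\eta_i(g(n))=\sum_k\theta_{ik}n^k$ and $\eta'_i(g(n))=\sum_k\theta'_{ik}n^k$. After multiplying the characters by a positive integer of size at most $K$ \cite[Lemma~7.10]{GT1}, we have
$$
\|\theta_{ik}p^k+\theta'_{ik}p'^k\|_{\R/\Z}\le K(N/L)^{-k}\qquad(1\le k\le s).
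$$
There are at most $K$ possible tuples of characters. So we may fix the tuple and $p'$, and keep at least $L/K$ values of $p$. The sums of $2^k+1$ of the corresponding powers $p^k$ take at least $L^k/K$ values \cite[Lemma~3.3]{GT2}. For these integers $n\ll L^k$, the points $n\theta_{ik}$ lie in one arc of length $K(N/L)^{-k}$. Vinogradov's lemma \cite[Lemma~3.4]{GT2} now gives a positive integer $q\le K$ with $\|q\theta_{ik}\|_{\R/\Z}\le KN^{-k}$ for all $i,k$.

Therefore $g=\epsilon g'\gamma$ as in Section~\ref{SS:nil}, with $g'$ in the normal subgroup $G'=\bigcap_i\ker\eta_i$. All the characters $(\eta_i,\eta_i')$ vanish on $G'\times\{\mathrm{id}\}$, so $\xi$ vanishes on $G'_{(j)}$. We return to \eqref{E:corr} for $h$ itself, and split $P$ into at most $K$ progressions on which $\gamma(n)\Gamma=\gamma_0\Gamma$ is constant and $\epsilon(n)$ may be replaced by a constant $\epsilon_0$. On one of them \eqref{E:corr} holds for the nilsequence $\Phi(\epsilon_0\gamma_0\cdot\gamma_0^{-1}g'(n)\gamma_0\Gamma)$. This descends to a tame nilsequence on $G'/G'_{(j)}$, as required.
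\end{proof}

\subsection{Proof of Theorem~\ref{T:structure}}
We use a triple convolution, as in the proof of Hal\'asz's theorem in \cite{GHS}. We may assume that $f$ vanishes on the powers of the primes $p>N$. Let $\eta>0$ be small in terms of $\ve$. Let $\pi$ and $\pi'$ be the multiples of the indicator functions of the primes in $(N^\eta,N^{1/4}]$ and in $(y,N^{1/4}]$ for which $\sum_p\pi(p)/p=\sum_p\pi'(p)/p=1$. Let $\nu$ be the indicator function of the integers with no prime factor up to $y$, and let $\mathsf v:=\prod_{p\le y}(1-1/p)$. Thus $f=f^\flat*f\nu$, where $f^\flat$ is the restriction of $f$ to the $y$-smooth integers. Put
$$
h_1:=f\nu*f\pi*f\pi,\qquad \mathcal H(\psi):=\sum_m\frac{h_1(m)\overline{\psi(m)}}m,\qquad d\sigma_N:=\mathsf v^{-1}\mathcal H(\psi)\,d\psi,
$$
where $d\psi$ is counting measure in $\chi$ times $dt/2\pi$. The Euler product gives
$$
|\mathcal H(\psi)|\ll\mathsf v\log N\cdot e^{-\D(f,\psi;y,N)^2}\Big|\sum_p\frac{f(p)\pi(p)\overline{\psi(p)}}p\Big|^2 .
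$$
So \eqref{E:sieve} with $Q=N^{\eta/3}$ and $Y=y$ shows that $\sigma_N'$ has mass $O_\eta(1)$. We define
\begin{gather*}
h_2:=\int\psi\cdot(\nu*\pi')\,d\sigma_N,\qquad
f_{\rm un}:=f^\flat*(h_1-h_2)=f*f\pi*f\pi-\int f_\psi*\psi\pi'\,d\sigma_N,\\
f_{\rm er}:=(f-f*f\pi*f\pi)+\int(f_\psi*\psi\pi'-f_\psi)\,d\sigma_N .
\end{gather*}
If $n$ is not divisible by the square of a prime $p>y$, the two differences in $f_{\rm er}$ equal $f\cdot(1-1*\pi*\pi)$ and $f_\psi\cdot(1*\pi'-1)$ at $n$. The other $n$ have density $O(1/y)$. By the Tur\'an--Kubilius inequality, the mean absolute values of the two differences on $[N]$ are $O((\log(1/\eta))^{-1/2})$ and $o(1)$. This gives the bound for $f_{\rm er}$.

It remains to check the hypothesis of Lemma~\ref{L:typeII} on progressions for $f_{\rm un}$. Implied constants may now depend on $\eta$. Note that $h_1,h_2\ll\log N$ on $[2N]$. We claim that for $\chi$ primitive of modulus at most $y$,
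\begin{equation}\label{E:char}
\sum_{m\le x}(h_1-h_2)(m)\overline{\chi(m)}\ll xy^{-1/3}\qquad(N^{1/2}\le x\le N).
\end{equation}
If $\chi_1$ is also primitive of modulus at most $y$, the fundamental lemma of the sieve gives $\sum_{m\le u}(\nu\chi_1\bar\chi)(m)=\one_{\chi_1=\chi}\mathsf vu+O(uy^{-10}+N^{1/5})$ for all $u>0$. Hence the same holds with $\nu*\pi'$ in place of $\nu$ and $N^{9/20}$ in place of $N^{1/5}$. Let $W$ be $1$ on $[0,1]$, $0$ beyond $1+y^{-1/2}$, and linear in between, and let $\widetilde W$ be its Mellin transform. Partial summation gives
$$
\sum_mh_2(m)\overline{\chi(m)}W(m/x)=\frac1{2\pi}\int_{-y}^y\mathcal H(\chi n^{it})x^{1+it}\widetilde W(1+it)\,dt+O(x/y).
$$
By Mellin inversion, the corresponding sum for $h_1$ is the same integral taken over $\R$. Since $\mathcal H\ll\log N$ and $\widetilde W(1+it)\ll y^{1/2}t^{-2}$, the two sums differ by $O(xy^{-1/2}\log N)$. Passing to the sharp cutoff costs the same amount. This proves \eqref{E:char}.

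The function $h_1-h_2$ is supported on integers coprime to every $q\le y$. So the bound in \eqref{E:char} also holds for its sum over any residue class of modulus at most $y$. We convolve with $f^\flat(d)$, using this bound for $d\le Z$ (or the trivial one when $x<N^{1/2}$), and \eqref{E:Rankin} for $d>Z$. This gives $\sum_{n\in P}f_{\rm un}(n)\ll Ny^{-1/4}$ when $P$ has difference at most $y$. For larger differences this estimate is trivial. Lemma~\ref{L:typeII} completes the proof. \qed

\section{Maximal inequalities for two commuting transformations}\label{S:maximal}
We write
$$
A_N^W(w):=\sum_{n\in\Z}W_{(N)}(n)\,w(n)\,T^nF\cdot S^nG,\qquad \M_N^TH:=\sum_{n\in\Z}\varpi_{(N)}(n)\,T^nH .
$$
The average $A_N^W(w)$ formed with $T^d,S^d$ in place of $T,S$ is denoted by $A_N^{W,d}(w)$. All estimates are uniform in the system and in $F,G$. Let $\g_s(u):=(2\pi s)^{-1/2}e^{-u^2/2s}$.

\subsection{A matrix energy}\label{SS:energy}
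This subsection and the next adapt the method of \cite{O1,O2}. We often use that $\tr(ADBD)$ is nondecreasing in each of the positive semidefinite matrices $A,B$ when $D$ is Hermitian, and that inversion reverses the order on positive definite matrices.

\begin{lemma}\label{L:trace}
For $v\in\Z/3\Z$ let $W_v$ be square matrices and let $D_v$ be Hermitian matrices of norm $O(1)$. Put $U_v:=W_vW_v^*+W_{v-1}^*W_{v-1}$ and $\Pi_{v,\alpha}:=U_v(\alpha^2+U_v)^{-1}$. Then, uniformly in the dimension,
$$
|\tr(D_0W_0D_1W_1D_2W_2)|\ll\sum_v\int_0^\infty\alpha^2\tr(\Pi_{v,\alpha}D_v\Pi_{v,\alpha}D_v)\,d\alpha .
$$
\end{lemma}
\begin{proof}
For $\beta\in2^\Z$ let $W^{\le\beta}$ be the part of the singular value decomposition of $W$ with singular values at most $\beta$, and let $W^\beta:=W^{\le\beta}-W^{\le\beta/2}$. By telescoping, the trace is a sum over $\beta$ of three terms. Up to a cyclic relabeling, each is $\tr(D_0W_0^\beta D_1W_1'D_2W_2')$ with $W_i'\in\{W_i^{\le\beta},W_i^{\le\beta/2}\}$. Let $P$ and $P'$ be the orthogonal projections onto the ranges of $W_0^\beta$ and of its adjoint. The term is then
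$$
\ll\beta\,\|P'D_1W_1'\|_{\rm HS}\,\|W_2'D_0P\|_{\rm HS}.
$$
The map $U\mapsto U(\alpha^2+U)^{-1}$ preserves order. So for $\alpha\in[\beta/2,\beta]$ we have $P'\le C\Pi_{1,\alpha}$ and $W_1'W_1'^*\le C\alpha^2\Pi_{1,\alpha}$. Hence $\|P'D_1W_1'\|_{\rm HS}^2\ll\alpha^2\tr(\Pi_{1,\alpha}D_1\Pi_{1,\alpha}D_1)$. The other factor satisfies the same bound with $v=0$. Integrate over $\alpha\in[\beta/2,\beta]$ and sum over $\beta$.
\end{proof}

Let our matrices be indexed by a finite set of integers. Let $\rho_{s,p}$ and $\rho'_{s,p}$ be the diagonal matrices with entries $\g_s(n-p)$ and $\g_s'(n-p)$. For $\Sigma\ge0$ and $\rho>0$ put $L_\alpha(\Sigma,\rho):=\Sigma(\alpha^2+\rho\Sigma)^{-1}$. This equals $(\alpha^2\Sigma^{-1}+\rho)^{-1}$ when $\Sigma$ is invertible. We write $\int dp$ for integration over the plane $p_0+p_1+p_2=0$, using any two of the coordinates.

\begin{lemma}\label{L:heat}
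Let $B_1,B_2$ be matrices and $\vartheta\ge1$. Put $\rho:=\rho_{s,p_0}$, $\Sigma_i:=B_i\rho_{\vartheta s,p_i}B_i^*$ for $i=1,2$, $\Sigma_0:=\Sigma_1+\Sigma_2$, $L:=L_\alpha(\Sigma_0,\rho)$, and
$$
\CE(s):=\sum_{i=0}^2\int\tr\big((\rho^{1/2}\Sigma_i\rho^{1/2})^{3/2}\big)\,dp .
$$
Then for $0<s_0<s_1$, with an absolute implied constant,
$$
\int_{s_0}^{s_1}\int\int_0^\infty\alpha^2\tr(L\rho'L\rho')\,d\alpha\,dp\,ds\ll\CE(s_0)-\CE(s_1).
$$
\end{lemma}
\begin{proof}
Fix $\alpha$. Let $e_i:=\tr(\rho\Sigma_i)-\alpha^2\log\det(1+\alpha^{-2}\rho\Sigma_i)$ and $E_i(s):=\int e_i\,dp$. The $e_i$ are smooth, and they and their derivatives decay rapidly on the plane. Write $\partial_j:=\partial/\partial p_j$ and put
$$
I_0:=\alpha^2\tr(L\rho'L\rho'),\qquad I_{ij}:=\alpha^2\tr(M\,\partial_i\Sigma_i\,M\,\partial_j\Sigma_j),\qquad M:=(\alpha^2\rho^{-1}+\Sigma_0)^{-1}.
$$
These are the second derivatives of $e_0$, as a function of $\rho$ and of $\Sigma_0$, in the indicated directions. Since $2\partial_s\rho=\partial_0^2\rho$ and $2\partial_s\Sigma_i=\vartheta\partial_i^2\Sigma_i$ for $i=1,2$, the chain rule gives
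$$
2\partial_se_0=(\partial_0^2+\vartheta\partial_1^2+\vartheta\partial_2^2)e_0-I_0-\vartheta(I_{11}+I_{22}),\qquad\partial_1\partial_2e_0=I_{12}.
$$
The fields $\partial_i-\partial_j$ are tangent to the plane, so all the functions $\partial_i\partial_je_0$ have the same integral. Using $2I_{12}\le I_{11}+I_{22}$ we get
$$
-2E_0'=\int\big(I_0+\vartheta(I_{11}+I_{22})-(1+2\vartheta)I_{12}\big)\,dp\ge\int\big(I_0-\tfrac12(I_{11}+I_{22})\big)\,dp .
$$
Now use the same identity with $B_2=0$. The mixed term vanishes and $M$ increases, so $-2E_1'\ge\int I_{11}\,dp\ge0$. The same holds for $E_2$. Hence $\int I_0\,dp\le-2(E_0+E_1+E_2)'$. We integrate in $s$ and then in $\alpha$, noting that $\int_0^\infty(u-\alpha^2\log(1+u/\alpha^2))\,d\alpha$ is a positive constant times $u^{3/2}$.
\end{proof}

\subsection{An estimate for sparse test functions}
For $R\ge2$ let $\CK_R$ be the set of Schwartz functions $\kappa$ such that $\hat\kappa$ is supported in $[-1,1]$, is constant on $[-1/R,1/R]$, and has $C^5$-norm at most $R$. Such $\kappa$ satisfy $|\kappa|+|\kappa'|\ll R\varpi$.

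\begin{proposition}\label{P:key}
Let $\kappa\in\CK_R$, let $\chi$ be any sequence of period $r$ with $|\chi|\le1$, and let $r\le N_1<\dots<N_K$. Let $H_0,\dots,H_K$ be measurable functions bounded by $1$, with $H_0=H_K=0$, and put
$$
\CV:=\sum_{k=1}^K\int|H_k-H_{k-1}|\,\Big((\M_{N_k}^T+\M_{N_k}^S)(|H_k|+|H_{k-1}|)\Big)^{1/2}d\mu .
$$
Then
$$
\Big|\sum_{k=1}^{K-1}\int H_k\cdot\big(A^\kappa_{N_k}(\chi)-A^\kappa_{N_{k+1}}(\chi)\big)\,d\mu\Big|\ll R^C(\CV^{1/3}+\CV^{1/2}).
$$
\end{proposition}
\begin{proof}
\emph{Step 1: Transference.} Dividing Fourier transforms, we write $(v\kappa(v))'=\int\Theta(a)\g_3'''(v-a)\,da$ with $|\Theta(a)|\ll R^C(1+|a|)^{-4}$. With $s_k:=N_k^2$ this gives
\begin{equation}\label{E:kernel}
\kappa_{(N_k)}(n)-\kappa_{(N_{k+1})}(n)=\int\Theta(a)\int_{s_k}^{s_{k+1}}s^{3/2}\g_{3s}'''(n-a\sqrt s)\,\frac{ds}{2s}\,da .
\end{equation}
Fix $\Lambda>0$, a large integer $J$, a point $x\in X$ and a residue $u\bmod r$. We define matrices indexed by $[-3J,3J]$:
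\begin{align*}
F_0^k(n_0,n_1)&:=\Lambda\,\one_{|n_0|,|n_1|\le J}\,\chi(n_0+n_1+u)\,H_k(T^{-n_0}S^{-n_1}x),\\
F_1(n_1,n_2)&:=\sqrt r\,\one_{n_2\equiv u}\,F(T^{n_1+n_2}S^{-n_1}x),\\
F_2(n_2,n_0)&:=\sqrt r\,\one_{n_2\equiv u}\,G(T^{-n_0}S^{n_0+n_2}x).
\end{align*}
Consider
\begin{equation}\label{E:form}
\sum_k\sum_{n_0,n_1,n_2}F_0^k(n_0,n_1)F_1(n_1,n_2)F_2(n_2,n_0)\,(\kappa_{(N_k)}-\kappa_{(N_{k+1})})(n_0+n_1+n_2).
\end{equation}
Its average over $u$ and $x$, divided by $\Lambda(2J+1)^2$, tends as $J\to\infty$ to the sum that we wish to bound.

\emph{Step 2: Between two consecutive scales.} Fix $a$ and put $\vartheta:=4+a^2$. For $s\in[s_k,s_{k+1}]$ write $F_0=F_0^k$ and
$$
\tilde\rho_v:=\rho_{2s,p_v},\qquad W_v:=\tilde\rho_v^{1/2}F_v\tilde\rho_{v+1}^{1/2},\qquad D_v:=\sqrt s\,\rho'_{s,p_v}\tilde\rho_v^{-1}.
$$
The $D_v$ have norm $O(1)$. Since $\g_{3s}'''$ is the convolution of three copies of $\g_s'$, the sum of $F_0F_1F_2$ against $s^{3/2}\g_{3s}'''(n_0+n_1+n_2-a\sqrt s)$ is the integral of $\tr(D_0W_0D_1W_1D_2W_2)$ over the plane $p_0+p_1+p_2=a\sqrt s$. We apply Lemma~\ref{L:trace}. In its notation,
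$$
\tr(\Pi_{v,\alpha}D_v\Pi_{v,\alpha}D_v)=s\tr(\tilde L\rho'_{s,p_v}\tilde L\rho'_{s,p_v}),\qquad
\tilde L:=L_\alpha(F_v\tilde\rho_{v+1}F_v^*+F_{v-1}^*\tilde\rho_{v-1}F_{v-1},\,\tilde\rho_v).
$$
We have $\g_{2s}\ge\g_s/\sqrt2$, and $\g_{2s}(z)\ll\sqrt\vartheta\,\g_{\vartheta s}(z+b\sqrt s)$ for $b\in\{0,a\}$. Hence $\tilde L\le C\sqrt\vartheta\,L$, where $L$ is the matrix of Lemma~\ref{L:heat} for $B_1=F_v$ and $B_2=F_{v-1}^*$, at the point $(p_v,p_{v+1}-a\sqrt s,p_{v-1})$. Let $\CE_v^k$ be the corresponding energy. By that lemma and \eqref{E:kernel}, the contribution of $a$ to \eqref{E:form} is at most $C\vartheta|\Theta(a)|$ times
\begin{equation}\label{E:tele}
\sum_v\sum_{k=1}^{K-1}\big(\CE_v^k(s_k)-\CE_v^k(s_{k+1})\big)\le\sum_v\CE_v^0(s_1)+\sum_v\sum_{k=1}^K\big|\CE_v^k(s_k)-\CE_v^{k-1}(s_k)\big| .
\end{equation}

\emph{Step 3: The cost of changing $H_{k-1}$ to $H_k$.} Each integrand in the energy is $\tr((YY^*)^{3/2})$, where $Y$ is one of the matrices $\rho^{1/2}B_i\rho_{\vartheta s,p_i}^{1/2}$, or both placed side by side. As $s\ge r^2$, each Gaussian has sum $O(1/r)$ on a residue class modulo $r$. For $k=0$ this gives $\tr(YY^*)\ll1$, and so $\CE_v^0(s_1)\ll\|F_1\|_{\rm HS}^2+\|F_2\|_{\rm HS}^2\ll J^2$.

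The gradient of $\tr((YY^*)^{3/2})$ is $3(YY^*)^{1/2}Y$. Corresponding rows of $(YY^*)^{1/2}$ and $Y$ have equal norms. So an entry of the gradient is at most three times the product of the norms of the row and the column of $Y$ through that entry. Take $v=0$, $s=s_k$, and move $F_0$ along the segment from $F_0^{k-1}$ to $F_0^k$. Row $n_0$ of $Y$ has squared norm $O((1+\Lambda)^2\g_s(n_0-p_0))$. Column $n_1$ has squared norm $\g_{\vartheta s}(n_1-p_1)\sum_n\g_s(n-p_0)|F_0(n,n_1)|^2$. Integrating in $p_1$, and in $p_0$ by the Cauchy--Schwarz inequality, we bound the change in the energy by
$$
C(1+\Lambda)\sum_{n_0,n_1}|F_0^k-F_0^{k-1}|(n_0,n_1)\Big(\sum_n\g_{2s}(n-n_0)\big(|F_0^k|^2+|F_0^{k-1}|^2\big)(n,n_1)\Big)^{1/2}.
$$
The case $v=1$ is symmetric, and for $v=2$ the energy does not change. Thus the integral of \eqref{E:tele} over $x$ is $O(J^2(1+\Lambda^2(1+\Lambda)\CV))$, uniformly in $a$ and $u$. Integrating in $a$, we bound the sum in the statement by $O(R^C(\Lambda^{-1}+\Lambda(1+\Lambda)\CV))$. Take $\Lambda=\CV^{-1/3}$ if $\CV\le1$ and $\Lambda=\CV^{-1/2}$ otherwise.
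\end{proof}

To reach other kernels, let $W$ be smooth and supported in $[0,1]$, with $|W|\le1$ and $|W'|\le R$. Fix $\varphi$ with $\hat\varphi$ smooth, supported in $[-1,1]$, and equal to $1$ on $[-1/2,1/2]$. Define $\kappa$ by $\kappa_{(R^{-2})}:=W*\varphi_{(R^{-2})}-W*\varphi_{(R)}+(\int W)\varphi_{(R)}$, with convolution on $\R$. Then
\begin{equation}\label{E:approx}
\kappa\in\CK_{R^C}\qquad\text{and}\qquad|W-\kappa_{(R^{-2})}|\ll R^{-1}(\varpi+\varpi_{(R)}).
\end{equation}

\begin{corollary}\label{C:unweighted}
For periodic $w$, the averages $\frac1N\sum_{n\le N}w(n)T^nF\cdot S^nG$ converge almost everywhere.
\end{corollary}
\begin{proof}
Splitting into residue classes, we may assume that $w=1$. By \eqref{E:approx} it suffices to show that $A_N:=A_N^\kappa(1)$ converges almost everywhere for $\kappa\in\CK_R$. Otherwise there is $\lambda>0$ such that, for every $J$, there are scales $N_1<\dots<N_K$ with the following property: on a set of measure at least $\lambda$ one can measurably choose $J$ disjoint intervals $[i,j)$ with $|A_{N_i}(x)-A_{N_j}(x)|>\lambda$. For $k$ in such an interval let $H_k(x)$ be the conjugate phase of this difference, and let $H_k(x)=0$ otherwise. Then $\CV\ll J$, and Proposition~\ref{P:key} gives $\lambda^2J\ll R^CJ^{1/2}$. This fails for large $J$.
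\end{proof}

\subsection{Weights with small $U^3$-norm}
We begin with an easy case of Bourgain's multi-frequency maximal inequality \cite{B89}.

\begin{lemma}\label{L:multi}
Let $P(n,x)=\sum_\theta a_\theta(x)\e(n\theta)$ be nonnegative, where $\theta$ runs over the fractions modulo $1$ with denominator at most $Y$, and $Y\ge2$ is an integer. Then
$$
\Big\|\sup_{N\ge Y^2}\sum_n\varpi_{(N)}(n)P(n,S^nx)\Big\|_2^2\ll(\log Y)^2\,\E_n\|P(n,\cdot)\|_2^2 .
$$
\end{lemma}
\begin{proof}
By positivity we may replace $\varpi$ by $\one_{[-1,1]}$. For $N\ge Y!$, apply the maximal ergodic theorem for $S^{Y!}$ to $\E_{n\in[Y!]}P(n,S^nx)$. For the other $N$, use positivity again to take $N$ dyadic and to replace the kernel by an even Schwartz function $k\ge0$ with $\hat k$ supported in $(-1/4,1/4)$. Let $E_N$ be the spectral projection of $S$ onto the union of the disjoint arcs of radius $1/(4N)$ around the points $-\theta$. Project each $a_\theta$ onto its own arc of radius $1/(4Y^2)$, and let $a$ be the sum of these projections. Then $\|a\|_2^2\le\sum_\theta\|a_\theta\|_2^2=\E_n\|P(n,\cdot)\|_2^2$. By the spectral theorem, the differences between our averages and $\hat k(0)E_Na$ have squared norms with sum $O(\|a\|_2^2)$. The $O(Y\log Y)$ projections $E_N$ are nested, so the Rademacher--Menshov inequality finishes the proof.
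\end{proof}

\begin{proposition}\label{P:max}
Let $Q\ge2$ be an integer, $R\ge2$, and let $W$ be as in \eqref{E:approx}. Let $w(n)=\chi(n)\sum_{d\le Q}\lambda_d\one_{d\mid n}$, where $|\lambda_d|\le1$ and $\chi$ is a sequence of period $r\le Q$ with $|\chi|\le1$. If $\delta\ge\max(\norm w_{U^3},1/Q)$, then
$$
\Big\|\sup_{N\ge Q^{30}}|A_N^W(w)|\Big\|_1\ll(R\log Q)^C\delta^c .
$$
\end{proposition}
\begin{proof}
By \eqref{E:moments} we may assume that $\delta\le1$ and $R\le Q$. It suffices to prove the bound for $A_N:=A_N^\kappa(w)$, with $\kappa\in\CK_R$ and $N\ge Q^{23}$. Indeed, we can then use \eqref{E:approx} with $R\delta^{-c'}$ in place of $R$, for a small $c'>0$, and bound the error by \eqref{E:moments}.

\emph{Step 1: The averages are small along orbits.} We claim that
\begin{equation}\label{E:onesided}
\norm\Xi_1\ll R(\log Q)^C\delta^{1/4},\qquad\text{where }\ \Xi:=\sup_{N\ge Q^{23}}(\M_N^T+\M_N^S)|A_N| .
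\end{equation}
By symmetry we consider only $\M_N^T$. For fixed $x$ and $N$ there are numbers $z_i$ of modulus $1$ with
$$
\M_N^T|A_N|(x)=\sum_{i,n}\varpi_{(N)}(i)\kappa_{(N)}(n)\,z_i\,F(T^{i+n}x)\,w(n)\,G(T^iS^nx).
$$
Let $L:=Q^{21}$. We replace $(i,n)$ by $(i+a,n+b-a)$ and average over $a,b\in[L]$. Leaving the two kernels unshifted causes an error $O(RQL/N)=O(R\delta)$. The factor $z_{i+a}$ does not depend on $b$, and $F(T^{i+n+b}x)$ does not depend on $a$. Two applications of the Cauchy--Schwarz inequality therefore bound the average over $a,b$ by $P(n,T^iS^nx)^{1/4}$, where
$$
P(n,x):=\E_{a,a'\in[L]}\big|\E_{b\in[L]}\,w(n+b-a)\overline{w(n+b-a')}\,G(T^aS^{b-a}x)\overline{G(T^{a'}S^{b-a'}x)}\big|^2 .
$$
The function $|\E_n\Delta_{h}\Delta_{h'}w(n)|^2$ is a trigonometric polynomial in $(h,h')$ with mean $\norm w_{U^3}^8$. Its frequencies have denominators at most $Q^9$, and the moduli of its coefficients have sum at most $Q^{16}$. So its average over $h=a-a'$ and $h'=b'-b$ is at most $\delta^8+O(Q^{16}(Q^9/L)^2)\ll\delta^8$. It follows that $\E_nP(n,x)\ll\delta^4$. Also $\E_nP(n,x)^3\le\E_n|w(n)|^{12}\ll(\log Q)^C$, and hence $\E_nP(n,x)^2\ll\delta^2(\log Q)^C$. Now \eqref{E:onesided} follows from H\"older's inequality, Lemma~\ref{L:multi} with $Y=Q^5$, and the maximal ergodic theorem for $T$.

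\emph{Step 2: Excursions.} By continuity in $N$ it suffices to consider finitely many scales $Q^{23}\le N_1<\dots<N_K$, and we may assume that $N_{k+1}\le2N_k$. For $0<\lambda\le1$ let $E$ be the set where $\max_k|A_{N_k}|>\lambda$ and $|A_{N_K}|\le\lambda/2$. For $x\in E$ let $i$ be the first index with $|A_{N_i}(x)|>\lambda$, and let $j$ be the first later index with $|A_{N_j}(x)|\le\lambda/2$. For $i\le k<j$ let $H_k(x)$ be the conjugate phase of $A_{N_i}(x)-A_{N_j}(x)$. In all other cases let $H_k(x)=0$. Then
\begin{equation}\label{E:H}
\sum_k|H_k-H_{k-1}|\le2,\qquad|H_k|\le2|A_{N_k}|/\lambda .
\end{equation}
Since $A_N=\sum_d\frac{\lambda_d}dA_{N/d}^{\kappa,d}(\chi(d\,\cdot))$, Proposition~\ref{P:key} gives
$$
\frac\lambda2\,\mu(E)\le\sum_k\int H_k\cdot(A_{N_k}-A_{N_{k+1}})\,d\mu\ll R^C\sum_{d\le Q}\frac{\CV_d^{1/3}}d,
$$
where $\CV_d\ll1$ is the quantity $\CV$ for $T^d,S^d$ and the scales $N_k/d$. For $0\le H\le2$, the Cauchy--Schwarz inequality and \eqref{E:moments} give
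$$
\sum_{d\le Q}\frac1d\M_{N/d}^{T^d}H=\sum_n\varpi_{(N)}(n)\tau_Q(n)\,T^nH\ll(\log Q)^C(\M_N^TH)^{1/2},
$$
and likewise for $S$. For $N=N_k$ and $H=|H_k|+|H_{k-1}|$ this is $O((\log Q)^C(\Xi/\lambda)^{1/2})$, by \eqref{E:H}. H\"older's inequality and the first bound in \eqref{E:H} now give
$$
\sum_{d\le Q}\frac{\CV_d^{1/3}}d\ll(\log Q)^C(\norm\Xi_1/\lambda)^{1/12}.
$$
Moreover $\|A_{N_K}\|_1\ll\norm\Xi_1$. Therefore $\mu(\max_k|A_{N_k}|>\lambda)\ll(R\log Q)^C\lambda^{-2}\delta^{1/48}$. As $A_N\ll R(\log Q)^C$ everywhere, the choice $\lambda=\delta^{1/144}$ completes the proof.
\end{proof}

\subsection{Twisted characters}
From now on $\phi$ is a fixed smooth function with compact support in $(0,1)$ and $|\phi|\le1$. Implied constants may depend on it. Proposition~\ref{P:max} loses a power of $|t|$ when the weight contains $n^{it}$, so large $t$ need a separate argument. It uses the telescoping technique of \cite{Ko,DKST}.

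\begin{proposition}\label{P:arch}
We have $\|\sup_{N\ge\q(\psi)^2}|A_N^\phi(\psi)|\,\|_1\ll(2+|t|)^{-1/10}$.
\end{proposition}
\begin{proof}
We may assume that $t\ge2$ and that $F,G$ are real. Splitting into classes modulo $r$ reduces us, with error $O(1/t)$, to bounding $\sup_{N\ge t^2}|A_N^W(1)|$ for $W(v)=v^{it}\phi(v)$. With the same error we may instead take $W=(v^{1+it}\phi)'/(1+it)=:v^{it}\phi_1$, which has integral $0$. For real, bounded, compactly supported functions $\mathsf F,\mathsf G$ on $\R^2$ put
$$
B_N(a,b):=\int W_{(N)}(z-a-b)\,\mathsf F(b,z)\,\mathsf G(a,z)\,dz .
$$
Taking $\mathsf F(b,z)=F(T^{\lfloor z\rfloor-\lfloor b\rfloor}S^{\lfloor b\rfloor}x)$ and $\mathsf G(a,z)=G(T^{\lfloor a\rfloor}S^{\lfloor z\rfloor-\lfloor a\rfloor}x)$ on a large box reproduces $A_N^W(1)(T^{\lfloor a\rfloor}S^{\lfloor b\rfloor}x)$ up to $O(t/N)$. By transference it suffices to bound $\|\sup_N|B_N|\,\|_2^2$ by the right side of
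\begin{equation}\label{E:square}
\int_0^\infty\|B_N\|_2^2\,\frac{dN}N\ll t^{-1/5}\big(\|\mathsf F\|_4^4+\|\mathsf G\|_4^4\big).
\end{equation}
Applying $-N\partial_N$ to $N^{it}B_N$ replaces $W$ by $v^{it}(v\phi_1)'$, which also has integral $0$. By the Sobolev inequality in $\log N$, it is thus enough to prove \eqref{E:square} when $W$ is the real or imaginary part of one of these two kernels.

Let $\mathsf F_{z,h}(b):=\mathsf F(b,z)\mathsf F(b,z+h)$ and $\Phi_{\mathsf F}(\xi,h):=\int|\widehat{\mathsf F_{z,h}}(\xi)|^2dz$. We claim that for all $h$ and all $u>0$,
\begin{equation}\label{E:twisted}
\int\Phi_{\mathsf F}(\xi,h)\,d\xi\le\|\mathsf F\|_4^4,\qquad\iint_{|\xi h|\le u}|\xi|\,\Phi_{\mathsf F}\,d\xi\,dh\ll u\|\mathsf F\|_4^4 .
\end{equation}
The first bound follows from Plancherel's theorem. For the second, let $I(s',s):=\iint\g_{s'}(h)e^{-s\xi^2}\Phi_{\mathsf F}$, which lies in $[0,\|\mathsf F\|_4^4]$. It is a superposition, with positive weights independent of $s'$, of the quantities $\langle\g_{s'}*U,U\rangle$ with $U(z)=\mathsf F(b,z)\mathsf F(b',z)$. So it is nonincreasing in $s'$, and
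$$
-\frac d{ds}I(u^2s,s)\ge\iint\g_{u^2s}(h)\,\xi^2e^{-s\xi^2}\,\Phi_{\mathsf F}\,d\xi\,dh .
$$
Integrating in $s$ and keeping only $1\le s\xi^2\le2$ proves the claim.

Let $m(\xi,h):=\int W(v)W(v+h)\e(-v\xi)\,dv$. Expanding the square gives
$$
\|B_N\|_2^2=\iint N^{-1}m(N\xi,h/N)\,\Phi(\xi,h)\,d\xi\,dh,\qquad\Phi:=\int\e(z\xi)\widehat{\mathsf F_{z,h}}(\xi)\widehat{\mathsf G_{z,h}}(\xi)\,dz,
$$
and $|\Phi|\le\Phi_{\mathsf F}+\Phi_{\mathsf G}$. The second derivative test gives $m\ll(t|h|)^{-1/2}$, and integration by parts gives $m\ll t/|\xi|$. The function $m(0,\cdot)$ is even, supported in $[-1,1]$, and has integral $0$. So $k(h):=h^{-1}\int_0^hm(0,u)\,du$ is supported in $[-1,1]$, and $k\ll\min(1,(t|h|)^{-1/2})$. Write $m=m_0+m_1$ with $m_0:=(m(0,h)+2\xi^2k(h))e^{-\xi^2}$. Then
$$
N^{-1}m_0(N\xi,h/N)=-N\partial_N\big(N^{-1}k(h/N)e^{-N^2\xi^2}\big).
$$
By the first bound in \eqref{E:twisted}, the contribution of $m_0$ to the integral over any compact range of $N$ is acceptable, since $\|k\|_1\ll t^{-1/2}$. The function $m_1$ is supported on $|h|\le1$ and satisfies
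$$
m_1\ll\min\big((t|h|)^{-1/2},|\xi|,t/|\xi|\big)\ll t^{-1/5}|h|^{-2/5}\min(|\xi|,1/|\xi|)^{1/5}.
$$
Hence $\int_0^\infty N^{-2}|m_1(N\xi,h/N)|\,dN\ll t^{-1/5}|h|^{-1}\min(|\xi h|,1/|\xi h|)^{1/5}$. We apply the second bound in \eqref{E:twisted} on each dyadic range of $|\xi h|$ and sum. This proves \eqref{E:square}.
\end{proof}

\begin{proposition}\label{P:block}
Let $Q,D$ be powers of $2$ and let $\psi$ be a twisted character with $D/2<\max(Q,\q(\psi))\le D$. If $w=\sum_{Q/2<q\le Q}\gamma_q\cc_q$ with $|\gamma_q|\le1/q$, then
$$
\Big\|\sup_{N\ge D^{31}}|A_N^\phi(\psi w)|\Big\|_1\ll D^{-c}.
$$
\end{proposition}
\begin{proof}
We have $w=\sum_{d\le Q}\lambda_d\one_{d\mid n}$ with $|\lambda_d|\le2$. Expanding $\chi$ in additive characters, Lemma~\ref{L:norms}(ii) gives $\|\chi w\|_{U^3}\ll r^{1/2}Q^{-1/5}$. Up to a factor $O((\log D)^C)$, the norm in the statement is bounded by each of
$$
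\q(\psi)^CQ^{-c},\qquad(2+|t|)^Cr^{-c},\qquad(2+|t|)^{-1/10}.
$$
The first bound is Proposition~\ref{P:max}, with $D$ in place of $Q$, for the weight $\chi w/2$ and the kernel $v^{it}\phi(v)$. For the other two we use $|A_N^\phi(\psi w)|\le2\sum_{d\le Q}d^{-1}|A_{N/d}^{\phi,d}(\psi)|$, and apply either Proposition~\ref{P:max} and Lemma~\ref{L:norms}(i) to the weight $\chi$, or Proposition~\ref{P:arch}. Choose $c_2>0$ small and then $c_1>0$ much smaller. If $2+|t|\ge D^{c_1}$, use the third bound. Otherwise, if $r\ge D^{c_2}$, use the second. In the remaining case $Q=D$ for large $D$, and we use the first.
\end{proof}

\section{Proof of main results}
\subsection{Proof of Theorem~\ref{T:1} for aperiodic functions}
By the Cauchy--Schwarz inequality and Birkhoff's theorem, it suffices throughout the proof of Theorem~\ref{T:1} to consider $|F|,|G|\le1$. Let $f$ be aperiodic. It is enough to show, for each $\phi$, that $A_N^\phi(f)\to0$ almost everywhere along the powers of $2$. Indeed, up to any given error, the cutoffs $\one_{[0,u]}$ with $1/2\le u\le1$ are approximated by finitely many $\phi$. Below, $N$ is a large power of $2$.

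Fix $\ve>0$ and apply Theorem~\ref{T:structure} with $A=2$ and with $s$ given by Lemma~\ref{L:PET}. Expanding $\phi$ in a Fourier series, we get $\|A_N^\phi(f_{\rm un})\|_2\ll(\log N)^{-2}$. This is summable, so $A_N^\phi(f_{\rm un})\to0$ almost everywhere. Also $|A_N^\phi(f_{\rm er})|\le\ve$. It remains to prove that
\begin{equation}\label{E:goal}
\int|A_N^\phi(f_\psi)|\,d|\sigma_N|(\psi)\to0\quad\text{almost everywhere.}
\end{equation}
Implied constants may depend on $\ve$, and $o(1)$ in an exponent is uniform in all other parameters.

\emph{Step 1: Expansion in Ramanujan sums.} For $p\le y$ let $g_p(m):=(f\bar\psi)(p^{v_p(m)})$ if $p\nmid r$, and $g_p:=1$ if $p\mid r$. Then $f_\psi$ is the Dirichlet convolution of $\psi\prod_{p\le y}g_p$ with the restriction of $f$ to the integers $d\mid r^\infty$. Write $g_p(m)=\sum_{j\ge0}b_{p,j}\one_{p^j\mid m}$, so that $|b_{p,j}|\le2$. Since $\one_{p^j\mid m}=p^{-j}\sum_{k\le j}\cc_{p^k}(m)$, we get
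$$
g_p=\sum_{k\ge0}\gamma_{p,k}\,\cc_{p^k},\qquad\gamma_{p,k}:=\sum_{j\ge k}b_{p,j}p^{-j};
$$
the first sum is finite at each $m\ge1$. The coefficient $\gamma_{p,0}$ is the mean of $g_p$, and
\begin{equation}\label{E:gamma}
|\gamma_{p,0}|\le1,\qquad|\gamma_{p,k}|\le4p^{-k},\qquad\partial_t\gamma_{p,k}\ll(k+1)p^{-\max(k,1)}\log p .
\end{equation}
For $p\nmid r$ we also have $\gamma_{p,0}=1-(1-f(p)\overline{\psi(p)})/p+O(p^{-2})$.

For a power of two $Q\le2Z$, put $z:=\min(Q,y)$ and
$$
w_{Q,\psi}:=\sum_{\substack{Q/2<q\le Q\\ q\ z\text{-smooth}}}\Big(\prod_{p\le z}\gamma_{p,v_p(q)}\Big)\cc_q,\qquad
B_{N,Q}(\psi):=\sum_{\substack{d\mid r^\infty\\ d\le Z}}\frac1d\,\big|A_{N/d}^{\phi,d}(\psi w_{Q,\psi})\big| .
$$
Let $D=D(Q,\psi)$ be the power of two defined in Proposition~\ref{P:block}. The terms with $Q/2<q\le Q$ in the expansion of $\prod_{p\le y}g_p$ add up to $w_{Q,\psi}\prod_{z<p\le y}\gamma_{p,0}$, and
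$$
\prod_{z<p\le y}|\gamma_{p,0}|\ll\exp\big(\D(f,\psi;y,N)^2-\D(f,\psi;D,N)^2\big).
$$
The terms with $q>Z$ or $d>Z$ are negligible by \eqref{E:Rankin}. So the integral in \eqref{E:goal} is at most $o(1)+C\sum_D\mathcal B_D(N)$, where $D$ runs over the powers of $2$ and
$$
\mathcal B_D(N):=\sum_{Q\le2Z}\int_{D(Q,\psi)=D}e^{-\D(f,\psi;D,N)^2}B_{N,Q}(\psi)\,d\sigma_N'(\psi).
$$
By \eqref{E:gamma}, the coefficients of $w_{Q,\psi}$ and their $t$-derivatives are $O(Q^{o(1)}/q)$. Also $\sum_{d\mid r^\infty}1/d\ll r^{o(1)}$, and $n^{it}$ may be replaced by $(nd/N)^{it}$ inside the absolute value. Hence $B_{N,Q}(\psi)$ is bounded by $O(D^{o(1)})$, and so is its Lipschitz constant in $t$.

As $f$ is aperiodic, monotonicity and compactness give $\inf_{\q(\psi)\le D}\D(f,\psi;D,N)\to\infty$ for fixed $D$. So $\mathcal B_D(N)\to0$ for every $D$. By dominated convergence in $D$, \eqref{E:goal} follows once we show that
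\begin{equation}\label{E:BD}
\big\|\sup_N\mathcal B_D(N)\big\|_1\ll D^{-c}.
\end{equation}

\emph{Step 2: Proof of \eqref{E:BD}.} We may assume that $D$ is large. In all terms $D$ and $d$ are $N^{o(1)}$, so Proposition~\ref{P:block} applies. It gives an absolute $\beta>0$ such that, for fixed $Q$ and $\psi$,
\begin{equation}\label{E:fixed}
\big\|\sup_NB_{N,Q}(\psi)\big\|_1\ll D^{-2\beta},
\end{equation}
where the supremum is over any set of scales that share the same value of $z$. Put $N_D:=\exp(D^\beta)$. There are $O(D^\beta)$ scales $N\le N_D$. For each of them we integrate \eqref{E:fixed} against $\sigma_N'$, and we then add the results. These scales contribute $O(D^{-\beta}\log D)$.

For $N>N_D$ we have $y\ge D$, so $z=Q$. Call $\psi$ \emph{exceptional} if $\q(\psi)\le D$ and $\D(f,\psi;D,N_D)^2\le\frac\beta5\log D$. This notion does not depend on $N$. The other $\psi$ contribute $O(D^{-\beta/5+o(1)})$ at every point. By \eqref{E:repulsion} and the triangle inequality, all exceptional $\psi$ have the same $\chi$, and their parameters $t$ lie in an interval of length $1$. For each $Q$, choose $O(D^\beta)$ of those with $D(Q,\psi)=D$ whose parameters form a $D^{-\beta}$-net. By \eqref{E:fixed} and the Lipschitz bound, the exceptional characters contribute $O(D^{-\beta+o(1)})$. This proves \eqref{E:BD}. \qed

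\subsection{Proof of Theorem~\ref{T:1} for the remaining functions}
If $f$ is not aperiodic, then $\D(f,\psi;1,\infty)<\infty$ for some twisted character $\psi$. Put
$$
g:=f\bar\psi,\qquad u_N:=N^{-it}\exp\Big(-i\sum_{p\le N}\frac{\Im g(p)}p\Big).
$$
For $z\ge r$ let $g_z\in\CM$ equal $g$ on the powers of the primes $p>z$, and $1$ on the other prime powers. Outside a set of density $O(1/z)$ we have $g_z(n)=\exp(\sum(g(p)-1))+O(\sum|g(p)-1|^2)$, with sums over the primes $p>z$ dividing $n$. As $|g(p)-1|^2\le2(1-\Re g(p))$, the Tur\'an--Kubilius inequality gives
\begin{equation}\label{E:conc}
\lim_{z\to\infty}\limsup_{N\to\infty}\E_{n\in[N]}\Big|g_z(n)-\exp\Big(i\sum_{z<p\le N}\frac{\Im g(p)}p\Big)\Big|=0 .
\end{equation}
We can write $f(n)=n^{it}b_z(n)g_z(n)$, where $b_z\in\CM$ equals $\chi$ on the powers of the primes $p>z$. Outside a set of arbitrarily small density, $b_z$ agrees with a periodic sequence bounded by $1$. So, with $V_n=T^nF\cdot S^nG$, Corollary~\ref{C:unweighted} shows that the averages of $b_z(n)V_n$ converge almost everywhere. By partial summation, so does $N^{-1-it}\sum_{n\le N}n^{it}b_z(n)V_n$. It follows from \eqref{E:conc} that $u_N\E_{n\in[N]}f(n)V_n$ is almost everywhere a Cauchy sequence.

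If moreover $f\in\CM_{conv}$, then $f$ has a nonzero mean value on some residue class. Repeating the argument with $V_n$ the indicator function of this class shows that $(u_N)$ converges. So it can be replaced by $1$. \qed

\subsection{Proof of Theorem~\ref{T:2}}
As in \cite{Te}, we use the Borel--Cantelli lemma. Since the terms are bounded, it suffices to prove convergence along $N=\lfloor\lambda^k\rfloor$ for every rational $\lambda>1$. Apply Theorem~\ref{T:structure} with $A=2$ and with $s$ from Lemma~\ref{L:PET}. The component $f_{\rm er}$ contributes at most $\ve$, and the contributions of $f_{\rm un}$ have summable $L^2$-norms. For any fixed $B$, the hypothesis implies that the characters with $\q(\psi)\le(\log N)^B$ have $|\sigma_N|$-measure $o(1)$. So they contribute $o(1)$ at every point.

For the other $\psi$ write $f_\psi=h*\psi$. Here $h$ is multiplicative, supported on the $y$-smooth integers, and $|h(p^k)|\le2$. Lemma~\ref{L:PET}, applied to the sequences $(V_{dn})_n$, together with Lemma~\ref{L:norms}(i) and \eqref{E:Rankin}, gives
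$$
\big\|\E_{n\in[N]}f_\psi(n)V_n\big\|_2\ll\sum_{d\le Z}\frac{|h(d)|}d\norm\psi_{U^s[N/d]}+y^{-1/2}\ll\q(\psi)^{-c}\log N+y^{-1/2}.
$$
For large $B$ this is $O((\log N)^{-2})$, which remains summable after integration against $|\sigma_N|$. Letting $\ve\to0$ proves the first assertion.

Now let $\q(\psi)\le(\log N)^A$. By the Siegel--Walfisz theorem,
$$
\sum_{y<p\le N}\frac{\psi(p)}p=\one_{r=1}\int_{\log y}^{\log N}e^{itu}\,\frac{du}u+O_A(1).
$$
This is within $O_A(1)$ of the real segment $[0,\frac23\log\log N]$. So in case (i) we have
$$
\D(f,\psi;y,N)^2\ge\tfrac23\min(1,1-\cos2\pi\alpha)\log\log N-O_A(1).
$$
In case (ii), partial summation shows that the sum of $f\bar\psi$ over the odd $n\le x$ is $O_A(x(\log x)^{-2})$ for $x\ge\exp((\log N)^{1/6})$. Comparing with the Euler product, we get
$$
(\log N)^{1/6}\gg_A\Big|\sum_{n\text{ odd}}\frac{f(n)\overline{\psi(n)}}{n^{1+1/\log N}}\Big|\gg\frac{\log N}{(\log y)^2}\,e^{-\D(f,\psi;y,N)^2}.
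$$
Hence $\D(f,\psi;y,N)^2\ge\frac16\log\log N-O_A(1)$. \qed

\subsection{Proof of Corollary~\ref{C:sets}}
By Theorem~\ref{T:2}(i), the averages of $\e(j\alpha\omega(n))V_n$ tend to $0$ almost everywhere whenever $j\alpha\ne0$ in $\R/\Z$. Taking $V_n=1$ shows that $(\omega(n)\alpha)$ is equidistributed in the closed subgroup generated by $\alpha$. So $E$ has a density. Moreover, up to an error of arbitrarily small mean absolute value, $\one_E-d(E)$ is a finite linear combination of the weights $\e(j\alpha\omega(n))$ with $j\alpha\neq0$. The claim follows because $(V_n)$ is bounded. The same argument applies to $\Omega$. \qed

\end{document}
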